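# Randomization Beats Determinism for Online Makespan Minimization on Many Identical Machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** For online makespan minimization on $m$ identical machines, randomization has been known to help only for $m\le5$. For large $m$, the best randomized competitive ratio has been $1.916$ since 2002, well above the deterministic lower bound of $1.887111$. We give a randomized algorithm that is $1.887$-competitive for all sufficiently large $m$. Hence randomization strictly helps for infinitely many $m$.

The algorithm tosses one biased coin at the start and then follows one of two deterministic strategies.

## 1 Introduction

In online makespan minimization, each arriving job must be placed at once on one of $m$ identical machines, and the largest machine load is compared with the offline optimum. The problem goes back to Graham [8]. Bartal, Fiat, Karloff, and Vohra [5] showed that random choices lower the competitive ratio for $m=2$, and Seiden [13] showed the same for $m=3,4,5$. For general $m$, no randomized algorithm has been known to beat the deterministic lower bound; see, for example, [3, 4]. In this paper, we give such an algorithm for large $m$.

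### 1.1 Related Work

**Deterministic algorithms.** Graham's List Scheduling is $(2-\frac1m)$-competitive. For large $m$, the ratio was lowered to $1.986$ [5], $1.945$ [11], $1.923$ [1], and finally to $1.9201$ by Fleischer and Wahl [7]. Rudin [12] proved a lower bound of $1.88$. Xiao and Tan [15] recently raised it to $1.887111$ with a computer-generated instance on $8192$ machines. For $m=4$, Janke [10] passed the bound $\sqrt3$ using adversaries that branch on the algorithm's decisions.

**Randomized algorithms.** The best upper bound for general $m$ is $1.916$, due to Albers [2]. The classical lower bound tends to $\frac e{e-1}\approx1.582$ [6, 14]. Lin has raised it by $\frac1{715}$, as reported in [9].

### 1.2 Our Contribution

**Theorem 1.** *For all sufficiently large $m$, there is a $1.887$-competitive randomized online algorithm for makespan minimization on $m$ identical machines. It is a distribution over two deterministic algorithms.*

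The proof is self-contained and gives the ratio $1.88688+o(1)$. Together with the instance of Xiao and Tan, it yields a separation.

**Theorem 2.** *For every sufficiently large multiple $m$ of $8192$, the optimal randomized competitive ratio on $m$ machines is strictly smaller than the optimal deterministic one.*

A schedule is vulnerable when it is *flat*, meaning that even its least loaded machine is nearly full, so that one large job finishes late. To avoid this, an algorithm must stack jobs on loaded machines early, when doing so is expensive.

We divide this task between a *leader* and a *follower*. While many of the leader's machines are lightly loaded, its ratio is well below the target. The follower spends this slack on stacking and may temporarily exceed ratio $2$. If the leader later becomes flat, the follower still has a lightly loaded machine, and the optimum has caught up with its earlier stacking.

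Mixing two strategies whose weaknesses offset each other is the idea of Albers [2]. From the deterministic algorithms [5, 1, 7] we take the ideas of keeping machines lightly loaded, testing the steepness of the schedule before stacking, and counting jobs larger than half the optimum. We add two ingredients:

- a load limit for the follower, computed from a guarantee on the leader's future;
- an invariant, *tameness*, that permits stacking as soon as half of the machines are loaded.

Section 1.4 derives Theorem 2 from Theorem 1. Section 2 defines the algorithm, and Sections 3 and 4 prove Theorem 1. Appendix A verifies the numerical inequalities.

### 1.3 Problem Definition

Jobs of sizes $p_1,\dots,p_n>0$ arrive in this order, and each is assigned irrevocably before the next is revealed. A machine's *load* is the total size of its jobs, the *makespan* is the largest load, and $\mathrm{OPT}$ is the smallest makespan of an offline schedule. A randomized algorithm is *$c$-competitive* if its expected makespan is at most $c\cdot\mathrm{OPT}$ on every fixed sequence.

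*Time $t$* is the moment after job $t$ is placed. We write
$$L_t=\frac{p_1+\dots+p_t}{m},\qquad B_t=\max\{L_t,p_1,\dots,p_t\},\qquad x^+=\max\{x,0\}.$$
Loads are sorted as $\ell_1\le\dots\le\ell_m$, and the machine in position $\lceil m/2\rceil$ is the *median machine*. Averages over halves and quarters of the machines refer to the step function $x\mapsto\ell_{\lceil xm\rceil}$ on $(0,1]$. Asymptotic notation refers to $m\to\infty$ and is uniform in the job sequence.

### 1.4 Linear Adversaries

Let $c=1.887111$. Xiao and Tan [15, Section 2] construct, for $8192$ machines, numbers $r_1,\dots,r_N$ and a sequence of $N$ layers followed by one final job, with these properties:

- Layer $i$ consists of $8192$ jobs, each of size at least $r_i$.
- For every job $p$ of layer $i$, the sum $r_1+\dots+r_i+p$ is at least $c$ times the optimum of the prefix ending with that job.
- The final job $p$ satisfies $r_1+\dots+r_N+p\ge c\cdot\mathrm{OPT}$.

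*Proof of Theorem 2.* For $m=8192j$, repeat every job $j$ times in a row. Using $j$ disjoint groups of machines shows that no prefix optimum increases. A deterministic algorithm therefore reaches ratio $c$ the first time it puts two jobs of one layer on the same machine. If it never does so, it reaches ratio $c$ on the final job. Since $c>1.887$, the claim follows from Theorem 1. ∎

## 2 The Algorithm

**Tame schedules.** Each of the two algorithms has an integer *width* $A\le m/2$. For a *level* $y\ge0$, let $N(y)$ be the number of machines with load at most $y$. The *window* of $y$ consists of the $\min\{A,N(y)\}$ most loaded of these machines. Let $\operatorname{gap}(y)$ be $y$ minus the average load in the window, or $0$ if the window is empty. A subscript $t$ indicates the time.

Level $y$ is *violated* at time $t$ if both of the following hold:

- $\operatorname{gap}(y)>\frac12\max\{y,B_t\}$;
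- fewer than $m-N(y)$ of the first $t$ jobs have size at least $\operatorname{gap}(y)$.

A schedule is *tame* if no level is violated. The empty schedule is tame. A placement is *legal* if it produces a tame schedule.

**Lemma 3.** *In a tame schedule, placing a job on a least loaded machine is legal. If placing a job $p$ on a machine of load $\ell$ violates $y$, then $\ell\le y<\ell+p$, and at most $A$ machines had load in $[\ell,y]$.*

*Proof.* For $y\notin[\ell,\ell+p)$, the number $N(y)$ is unchanged and the gap does not grow. Now let $y\in[\ell,\ell+p)$, so that $N(y)$ drops by one. Suppose that the machine is least loaded, or that more than $A$ machines have load in $[\ell,y]$. Then the gap does not grow and is at most $y-\ell<p$. So the new job is the one additional job that tameness requires. ∎

**Constants.** Let
$$\rho_0(v)=\min\{2.9v-1.9005,\ 1.846v-0.951\},$$
and let $v_0\approx0.827759$ solve $\rho_0(v_0)=\frac12$. Define $\chi(v)=0$ for $v\le v_0$ and
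$$\chi(v)=\int_{v_0}^v\Bigl(1-\frac1{2\rho_0(u)}\Bigr)du\qquad\text{for }v_0\le v\le1 .$$
The function $\chi$ is convex, and $0\le\chi'<\frac12$. Put
$$k=1.86,\qquad \xi=\chi(1)\approx0.049338,\qquad \kappa=2k(1-\xi)\approx3.53646,\qquad \alpha=1+\frac\kappa k=3-2\xi .$$

**Caps.** Let $\mu_t$ and $\psi_t=2L_t-\mu_t$ be the average loads of the upper and lower half of the *leader's* machines. Both are nondecreasing in $t$. The *caps* of the follower and the leader for job $t$ are, respectively,
$$\Gamma_t=k\max\Bigl\{(1-\xi)L_t,\ \max_{0\le s<t}\bigl[\mu_s-2L_t\,\chi(L_s/L_t)\bigr]\Bigr\},\qquad C_t=\min\Bigl\{1.846L_t,\ \alpha L_t-\frac{\Gamma_t}k\Bigr\}.\tag{1}$$
A job *fits* on a machine if the resulting load is at most the cap.

**Placement rule.** Each algorithm puts job $t$ on the most loaded *candidate* machine on which it fits and is legal. If there is none, it uses a least loaded machine. By Lemma 3, both schedules stay tame.

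- The **follower** has width $\lfloor m/2\rfloor$, and all machines are candidates. It simulates the leader to compute $\Gamma_t$.
- The **leader** has width $A=\lfloor m/4\rfloor$. Its median machine is always a candidate. Let $a_1$ and $a_2$ be the average loads of its lowest and second-lowest quarter. Its $A+1$ least loaded machines are also candidates if
$$\frac{a_2-\ell_{A+1}}{L_t/5}+\frac{\ell_{A+1}-a_1}{\max\{p_t,L_t/5\}}\le1 .\tag{2}$$

The randomized algorithm runs the leader with probability $\frac k{k+1}=\frac{93}{143}$, and the follower otherwise.

## 3 A Volume Bound for Tame Schedules

From now on, fix a sequence with $\mathrm{OPT}=1$. Then $B_t\le1$, at most $m$ jobs exceed $\frac12$, and all loads in both schedules are below $4$. Let job $\tau+1$ be the last job larger than $\frac12$, with $\tau=0$ if there is none. Fewer than $m$ of the first $\tau$ jobs exceed $\frac12$.

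We show that an algorithm with a generous cap can have all its loads above a level $y_0$ only if the average load is well above $y_0$. Consider either algorithm, with width $A$, and choose:

- a level $y_0\ge0$ below its minimum load at time $\tau$;
- a starting time $s\le\tau$ and a number $W$;
- numbers $0\le D_s\le\dots\le D_\tau\le\frac12$.

Assume the following for all $s\le t\le\tau$.

- **(A1)** If $t>s$ and $D_t>0$, the cap for job $t$ is at least $y_0+\frac12+D_t$.
- **(A2)** If $N_t(y_0)\le A$, the $m-2A$ largest loads sum to at least $mW-2Ay_0-O(1)$. This always holds for $W=y_0$.
- **(A3)** We have $y_0\ge\frac34$ or $D_t\le B_t/2$.

Put $\hat D_s=0$. For $t>s$, put $\hat D_t=D_t$ for the follower and $\hat D_t=\min\{D_t,L_t/5\}$ for the leader. Call job $t$ *large* if $p_t>\frac12+\frac12D_t$. Define
$$c_t(r)=\begin{cases}\max\{p_t-\frac12,D_t\}-\hat D_r&\text{if job $t$ is large},\\ p_t&\text{otherwise},\end{cases}\qquad f_t(j)=\min_{s\le r\le t}\Bigl(j\hat D_r+\sum_{r<i\le t}c_i(r)\Bigr).$$

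**Lemma 4.** *Under (A1)–(A3), we have $m(L_\tau-W)\ge f_\tau(A)-o(m)$.*

*Proof.* The definition of $f$ gives
$$f_t(j)\le j\hat D_t,\qquad f_t(j)\le f_{t-1}(j)+p_t,$$
and, if job $t$ is large and $i\ge0$,
$$f_t(j+1+i)\le f_{t-1}(j)+\max\{p_t-\tfrac12,D_t\}+iD_t .\tag{3}$$

**The invariant.** For $y\ge y_0$, write $d=y-y_0$. Call $(y,\pi)$ *admissible* at time $t$ if $N_t(y)\le A$, fewer than $m-N_t(y)$ of the first $t$ jobs exceed $\pi$, and
$$\max\{y/2,\ B_t/2,\ D_t-2d\}\le\pi\le\tfrac12+d .$$
Tameness then gives $\operatorname{gap}_t(y)\le\pi$. With $\varepsilon=m^{-1/2}$, put
$$\sigma=(2+\varepsilon)d+\tfrac12-\pi\ \ge d,\qquad \Omega_t(y,\pi)=m(L_t-W)+N_t(y)\bigl(\tfrac12-\sigma\bigr).$$
We prove by induction on $t$ that, for a sufficiently large constant $K$, every admissible pair satisfies
$$\Omega_t(y,\pi)\ge f_t\bigl(A-N_t(y)\bigr)-\sqrt m\Bigl(K+\sum_{N_t(y)<i\le A}\frac1i\Bigr).\tag{4}$$
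The lemma is the case $(y_0,\frac12)$ at time $\tau$.

Let $X=\sum_{i\le2A}(\ell_i-y)^+$ at time $t$. Suppose that the machines of load at most $y$ fall short of $y$ by at most $N_t(y)G+O(1)$ in total. Summing all loads and using (A2) gives
$$\Omega_t(y,\pi)\ge X+2\bigl(A-N_t(y)\bigr)d+N_t(y)(\pi-G)-O(\sqrt m).\tag{5}$$
With $G=\pi$, this proves (4) if $t=s$, if $D_t=0$, or if $N_t(y)=A$. If $N_t(y)=N_{t-1}(y)$, the pair was admissible at time $t-1$ and $\Omega$ grows by $p_t$, so (4) persists.

In the remaining case, job $t$ lifts a machine above $y$, and $N:=N_{t-1}(y)\le A$. Write
$$p=p_t,\qquad D=D_t,\qquad D'=D-2d\le\pi,\qquad G=\operatorname{gap}_{t-1}(y).$$
We have $G\le\pi$. Indeed, if $p>\pi$, the pair was admissible at time $t-1$. If $p\le\pi$, the lifted machine was within $\pi$ of $y$, and so are the other $N-1$ on average.

Suppose first that the algorithm is the leader and (2) fails. Then the job went to a least loaded machine, so $\ell_{A+1}-a_1\le\ell_{A+1}-y+4Np/m$. The failure of (2) yields $a_2-y\ge(1-4N/m)L_t/5$. Hence $X\ge(A-N)\hat D_t-O(1)$, and (5) gives (4).

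We may therefore assume that the $A+1$ least loaded machines are candidates. By (5), a sufficient condition for (4) is
$$X+N(\pi-G)\ge(A-N)D'-O(1).\tag{6}$$
In particular, we may assume $D'>0$.

**Obstructions.** Call a level $y'$ an *obstruction* if placing job $t$ instead on some machine of load above $y$ would violate $y'$. In that hypothetical schedule, let $\pi'$ be the gap of $y'$, and let $u$ be the fraction of its window with load above $y$. Put
$$N'=N_{t-1}(y')-1\ge N,\qquad d'=y'-y,\qquad F=\min\{A,N'\}-N .$$
Since $y'$ is violated while $y$ was not violated at time $t-1$, we have $\pi'>G$. The window machines of load at most $y$ are the most loaded such machines, so
$$d'\ge\pi'-(1-u)G\ge u\pi' .\tag{7}$$
Moreover,
$$u>\tfrac12\ \Longrightarrow\ \pi'\ge D .\tag{8}$$
Indeed, $2\pi'>y+d'>y+\pi'/2$ gives $\pi'>2y/3$. We also have $\pi'>B_t/2$, so (A3) applies. Finally,
$$F\pi'+N(\pi-G)\ge FD' .\tag{9}$$
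This is clear if $\pi'\ge D'$. Otherwise $u\le\frac12$ by (8), so $N\ge F$, and $\pi-G\ge D'-\pi'$.

Choose an obstruction $y'$ with $N'<A$ and $N'$ maximal. By (7), $N'd'\ge F\pi'$. If there is no such obstruction, set $y'=y$, $N'=N$, and $d'=F=0$. Let $\ell$ be the smallest load above $y'$ at time $t-1$; its machine is a candidate. Put $y^{\rm fit}=y_0+\frac12+D-p$. By (A1), the job fits on every load up to $y^{\rm fit}$. Let $y^*=\max\{y',y^{\rm fit}\}$.

**Case 1: $\ell\le y^{\rm fit}$.** The job fits on $\ell$ but went to a less loaded machine, so placing it on $\ell$ is illegal. This gives an obstruction $y''\ge\ell$, whose parameters we mark with double primes. By maximality, $N''\ge A$.

If $u''<1$, then $u''A=N''-N\ge A-N$. At least $(A-N)+(1-u'')A-1$ of the lowest $2A$ machines lie above $y''$, and each contributes at least $u''\pi''$ to $X$. Thus $X\ge(A-N)\pi''-O(1)$, and (9) for $y''$ gives (6).

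If $u''=1$, then $d''\ge D$ by (7) and (8). By Lemma 3, at least $A-N'-1$ of the lowest $2A$ machines lie above $y''$, and $A$ further ones lie above $y'$. Thus $X\ge(A-N')D'+N'd'-O(1)$, and (9) for $y'$ gives (6).

**Case 2: $\ell>y^{\rm fit}$ and $y^*-y_0\ge D/2$.** At least $2(A-N')+N'-1$ of the lowest $2A$ machines lie above $y^*$. Each contributes at least $\max\{D'/2,d'\}$ to $X$. Again $X\ge(A-N')D'+N'd'-O(1)$, which gives (6).

**Case 3: $\ell>y^{\rm fit}$ and $y^*-y_0<D/2$.** Here
$$p\ge\tfrac12+D-(y^*-y_0)>\tfrac12+\tfrac12D>\pi .\tag{10}$$
So the job is large, and $(y,\pi)$ was admissible at time $t-1$.

Suppose that no obstruction was chosen. Then $(y^*,\pi^*)$ with $\pi^*=\pi+(y^*-y)/2$ was admissible at time $t-1$. It has $N_{t-1}(y^*)=N$ and parameter $\sigma^*\ge\max\{\sigma,y^*-y_0\}$. Therefore
$$\Omega_t(y,\pi)-\Omega_{t-1}(y^*,\pi^*)\ge p-\tfrac12+\sigma^*\ge\max\{p-\tfrac12,D\},$$
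and (3) gives (4).

Otherwise, raising $y'$ to $y^*$ passes no load of the hypothetical schedule and raises the gap by the same amount. The level therefore stays violated, and we may assume $y'=y^*$. Now $\pi'\le d'+G\le\frac12+d+d'<p$. By (10), also $\pi'>p/2\ge D-2(d+d')$. Hence $(y',\pi')$ was admissible at time $t-1$. Let $\sigma'$ be its parameter.

By (7) and $G\le\min\{\pi,\pi'\}$,
$$2d'+\pi-\pi'\ \ge\ \pi+\pi'-2(1-u)G\ \ge\ \begin{cases}2u\pi&\text{if }u\le\frac12,\\ u(\pi+\pi')&\text{if }u>\frac12.\end{cases}$$
Both bounds are at least $u(\pi+D')$, the second by (8). Since $uN'=F$,
$$N'\sigma'-N\sigma\ge F(\sigma+\pi+D')+\varepsilon N'd'\ge F(\tfrac12+D)+\varepsilon N'd' .$$
If $\varepsilon N'd'\ge1$, it follows that
$$\Omega_t(y,\pi)-\Omega_{t-1}(y',\pi')=p-\tfrac{F+2}2+\sigma+\sigma'+N'\sigma'-N\sigma\ge\max\{p-\tfrac12,D\}+(F+1)D,$$
and (3) gives (4). If $\varepsilon N'd'<1$, then $d'<\sqrt m/N$, and (10) gives
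$$\Omega_t(y,\pi)-\Omega_{t-1}(y,\pi)=p-\tfrac12+\sigma\ge\max\{p-\tfrac12,D\}-\sqrt m/N .$$
The new term of the harmonic sum in (4) absorbs this error. ∎

For $t>r$, the definition of $c_t(r)$ implies
$$c_t(r)\ge p_t\,\frac{D_t-\hat D_r}{\frac12+D_t}.\tag{11}$$

**Corollary 5.** *Let $\rho=\max\{\frac12,\rho_0\}$ for the leader, and $\rho(v)=\max\{\frac12,\frac\kappa2v-0.9625\}$ for the follower. Put $\chi_\rho(v)=\int_0^v\bigl(1-\frac1{2\rho}\bigr)$. If (A1)–(A3) hold with $D_t=\rho(L_t)-\frac12$, then*
$$W\le1-\chi_\rho(1)+\chi_\rho(L_s)+o(1).$$

*Proof.* Let $r$ attain $f_\tau(A)$ and put $v=L_r$. Let $a=\frac14$ for the leader and $a=\frac12$ for the follower. Lemma 4 and (11) give
$$L_\tau-W\ge\chi_\rho(L_\tau)-\chi_\rho(v)+\hat D_r\Bigl(a-\int_v^1\frac1\rho\Bigr)-o(1).$$
The function $L-\chi_\rho(L)$ is increasing, so we are done if $r=s$. For $r>s$, it suffices to show that $\chi_\rho(v)\le\hat D_r\bigl(a-\int_v^11/\rho\bigr)$.

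If $\hat D_r=\rho(v)-\frac12$, this follows from $\chi_\rho'=(\rho-\frac12)/\rho$, because the integral of $1/\rho$ over $\{\rho>\frac12\}$ is less than $a$. That integral is about $0.246$ for the leader and $0.270$ for the follower.

Otherwise the algorithm is the leader, $v\ge v_0$, and $\hat D_r=v/5$. The right side minus the left side has second derivative $\frac2{5\rho}-(\frac v5+\frac12)\frac{\rho'}{\rho^2}<0$ on both pieces of $\rho_0$, and a continuous first derivative. It is thus concave. It is positive at $v_0$, and at $1$ because $\xi<\frac1{20}$. ∎

## 4 Proof of the Upper Bound (Theorem 1)

Let $M_L$ and $M_F$ be the makespans of the leader and the follower. We prove
$$kM_L+M_F\le\kappa+k+o(1).\tag{12}$$
This suffices, since $(\kappa+k)/(k+1)<1.88688$.

Let $\lambda$ and $\lambda_F$ be the minimum loads of the leader and the follower at time $\tau$, and let $\lambda_{\rm end}$ be the leader's final minimum load. Each term of the maximum in (1), viewed as a function of $L_t$, has slope in $[0,1]$. Hence every $\Gamma_t$ is at most
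$$\Gamma^*=k\max\Bigl\{1-\xi,\ \max_{s<n}\bigl[\mu_s-2\chi(L_s)\bigr]\Bigr\}.$$
Every job either fits or goes to a least loaded machine. Since $\Gamma^*>\frac32$, we get
$$M_L\le\max\Bigl\{\max_tC_t,\ 1+\lambda,\ \tfrac12+\lambda_{\rm end}\Bigr\},\qquad M_F\le\max\{\Gamma^*,\ 1+\lambda_F\}.\tag{13}$$

### Step 1: the follower's cap is affordable

**Lemma 6.** $k\lambda+\Gamma^*\le\kappa+o(1)$.

*Proof.* For every $s$,
$$\psi_s+\mu_s-2\chi(L_s)=2\bigl(L_s-\chi(L_s)\bigr)\le\kappa/k .$$
Thus $w=(\kappa-\Gamma^*)/k$ lies in $[0,1-\xi]$. If $\Gamma^*$ is attained by some $s>\tau$, then $\lambda\le\psi_s\le w$, as claimed.

Otherwise, fix $0<\gamma\le0.0002$ and suppose that $\lambda>y_0:=w+\gamma$. For $L_t\ge v_0$,
$$C_t-y_0\ge\min\{1.846L_t-0.951,\ 0.9998-\alpha(1-L_t)\}\ge\rho_0(L_t).$$
So (A1) holds for the leader in the setting of Corollary 5. So does (A3), since $\rho_0(1)-\frac12<v_0/2$.

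If $\Gamma^*=k(1-\xi)$, take $s=0$ and $W=y_0=1-\xi+\gamma$. If $\Gamma^*$ is attained by $s\le\tau$, take $W=(y_0+\mu_s)/2=1-\xi+\chi(L_s)+\gamma/2$. Either choice satisfies (A2) and contradicts Corollary 5 for large $m$. ∎

Next we show that $kC_t+\Gamma^*\le\kappa+k+O(1/m)$ for every $t$. A term of $\Gamma^*/k$ that already appears in $\Gamma_t/k$ is at most $\Gamma_t/k+\alpha(1-L_t)\le\alpha-C_t$. For a term with $s\ge t$, use
$$C_t\le\alpha L_t-(\mu_{t-1}-2\xi L_t)\le L_s+\psi_s+O(1/m),\qquad \mu_s-2\chi(L_s)\le\mu_s-2\xi L_s+\alpha(1-L_s).$$
These two bounds sum to $\alpha+O(1/m)$, and $k\alpha=\kappa+k$.

Finally, $\lambda_{\rm end}+\Gamma^*/k\le2$, so $k(\frac12+\lambda_{\rm end})+\Gamma^*\le\frac52k<\kappa+k$. By (13), we have proved (12) whenever $M_F\le\Gamma^*$. Since $C_t\le1.846$, it remains to prove
$$k\max\{\lambda,0.846\}+\lambda_F\le\kappa-1+o(1).\tag{14}$$

### Step 2: a bound for the follower alone

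Suppose that $\lambda_F>0.9625$. Since $\Gamma_t\ge\frac\kappa2L_t$, Corollary 5 applies to the follower with $s=0$ and $W=y_0=0.9625$. Here $\chi_\rho(1)>0.0379$, which gives a contradiction for large $m$. Thus $\lambda_F\le0.9625$. As $0.846k+0.9625<\kappa-1$, this proves (14) for $\lambda\le0.846$.

### Step 3: a flat leader has seen many sizable jobs

Assume $\lambda>0.846$, and write
$$h=\min\{\lambda,1-\xi\}=1-\xi-\eta,\qquad 0\le\eta\le0.105 .$$
Lemma 6 gives $\lambda\le h+o(1)$ and, for all $s<n$,
$$\mu_s\le h+2\eta+2\chi(L_s)+o(1).\tag{15}$$

Let $t_*$ be the first time at which the leader's median load is at least $h$, and put $L_*=L_{t_*}$. *Mark* every later job that lifts one of the leader's machines from below $h$ to at least $h$. There are $\lceil m/2\rceil-1$ marked jobs, and all arrive by time $\tau$. Put
$$b=0.856-2\eta,\qquad q(x)=b\bigl(0.29+1.15\min\{x,\tfrac14\}\bigr),\qquad \Lambda=0.744+0.58\eta .$$

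**Lemma 7.** *The following hold up to additive errors $o(1)$.*

1. *A marked job $t$ with $L_t\ge v_0$ has size at least $\frac12-2\eta$.*
2. *$L_*\le\Lambda$.*
3. *The $(xm)$-th marked job has size at least $\min\{q(x),\frac12-2\eta\}$.*

*Proof.* We suppress the errors. Let job $t$ be the $(xm)$-th marked job, and write $p=p_t$, $L=L_t$, and $\mu=\mu_{t-1}$. Then $h\le\mu\le2-h$. We first show
$$p\ge\min\{\alpha L-2\mu,\ 1.846L-\mu\}.\tag{16}$$
The job was not placed on the median machine. If it does not fit there, then $p>C_t-\mu$, and (16) follows from $C_t\ge\min\{1.846L,\alpha L-\mu\}$.

Otherwise, placing it there violates some level $y'$. By Lemma 3, the fraction of machines above $y'$ is $(1+\beta)/4$ for some $\beta\in[0,1]$. The window has average load below $y'/2$, so
$$y'/2\ge(1-\beta)h+\beta a_2,\qquad 2\mu\ge(1+\beta)y'+(1-\beta)h .$$
Eliminating $y'$ gives
$$(1-\beta)\bigl[(2+\beta)\mu-(3+2\beta)h\bigr]\ge\beta(1+\beta)(2a_2-\mu).$$
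The bracket is at most $-0.23$, so $a_2\le\mu/2$. Then $L\le\frac34\mu$, and $\alpha L-2\mu<0.21$. On the other hand, $p\ge h-a_2>0.26$. This proves (16).

By (15), (16), and the convexity of $\chi$, we have $p\ge Q(L)$, where
$$Q(L)=\tfrac12-2\eta+\begin{cases}1.718\,(L-v_0)&\text{if }L\ge v_0,\\ 2.9\,(L-v_0)&\text{if }L\le v_0.\end{cases}$$
This proves part 1. Part 2 is immediate if $Q(L_*)\le0$. Otherwise, counting marked jobs gives $\frac12\le\int_{L_*}^1dL/Q(L)$, which implies part 2 by Appendix A.2.

For part 3, we may assume $L\le v_0$. If the second term in (16) is the smaller one, then $p>0.74\mu>\frac12$. Otherwise, let $\Delta=\frac1m\sum_i(h-\ell_i)^+$ at time $t-1$. From $2L\ge\mu+h-2\Delta$ and $\mu\le h+2\eta$ we get
$$p+\alpha\Delta\ge b .$$
We bound $\Delta$ in terms of $\tilde p=\max\{p,L/5\}$.

- If the job went to a least loaded machine, then $\Delta\le(\frac12-x)p$. In all other cases, (2) holds.
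- If $\ell_{A+1}\ge h$, then $\Delta\le(\ell_{A+1}-a_1)/4\le\tilde p/4$.
- If $d=h-\ell_{A+1}>0$, then $x\le\frac14$, $d\le p$, and $a_2-\ell_{A+1}\ge4xd$. So (2) gives $\Delta\le(\frac12-x)d+\frac{\tilde p}4(1-20xd/L)^+$.

The last bound is convex in $d\in[0,\tilde p]$ and is largest at $d=\tilde p$. With $\bar x=\min\{x,\frac14\}$ and $20/L>24$, all three cases give
$$b\le\tilde p\Bigl[1+\alpha\bigl(\tfrac12-\bar x\bigr)+\tfrac\alpha4(1-24\bar x\tilde p)^+\Bigr].\tag{17}$$
The right side increases with $\tilde p$, and it is less than $b$ at $\tilde p=q(x)$ by Appendix A.3. Since $L/5<q(0)$, we conclude that $p\ge q(x)$. ∎

### Step 4: the two schedules are not both flat

Put $y_0=\kappa-1-kh-4/m$, which exceeds $\frac34$ for large $m$. Suppose that $\lambda_F>y_0$. We derive a contradiction, which proves (14).

Let $D=\frac12-2k\eta$, so that
$$kh=y_0+\tfrac12+D+\tfrac4m,\qquad y_0+\tfrac D2=\tfrac\kappa2-\tfrac34-\tfrac4m>1.0182 .\tag{18}$$
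If the follower's cap were always at least $kh$, this would force an average load above $1$. We must show that the delay before the cap reaches $kh$ does not use up this surplus.

**The follower's cap.** Let $g(z)=(1+z)\chi\bigl(\frac1{1+z}\bigr)$ and $\delta_0=2k\xi L_*$. Define
$$\delta(L)=\begin{cases}\delta_0+\kappa(L_*-L)&\text{if }L\le L_*,\\ 2kL_*\,g(L/L_*-1)&\text{if }L\ge L_*,\end{cases}\qquad \omega(L)=\bigl(\tfrac\kappa2L-kh\bigr)^+ .$$
The function $\delta$ is nonincreasing, and $\Gamma_t\ge kh-\delta(L_t)-4/m$. For $t>t_*$, this follows from the term $s=t_*$ in (1). For $t\le t_*$, it follows from the term $s=t-1$ and $\mu_{t-1}\ge h-2(L_*-L_{t-1})$.

We apply Lemma 4 to the follower with $s=0$, $W=y_0$, and
$$D_t=\begin{cases}D+\omega(L_t)&\text{if }\omega(L_t)>0,\\ (D-\delta(L_t))^+&\text{otherwise}.\end{cases}$$
Here $D_0=0$, since $L_*\ge h/2$. Let $r$ attain $f_\tau(A)$, and write $c_t=c_t(r)$ and $\theta=D-D_r$. If $\theta\le0$, then Lemma 4 and (18) give $L_\tau>1$, which is impossible. Hence $\omega(L_r)=0$ and $0<\theta\le\min\{D,\delta(L_r)\}$.

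Define
$$\mathrm{loss}=\frac\theta2+\int_0^{L_\tau}\omega-\frac1m\sum_{r<t\le\tau}c_t .$$
Lemma 4 and (18) give $L_\tau-\int_0^{L_\tau}\omega\ge1.0182-\mathrm{loss}-o(1)$. The left side is at most $1-\int_0^1\omega\le1-0.978\eta^2$. We therefore reach a contradiction once we show
$$\mathrm{loss}\le0.0181+0.978\eta^2+o(1).\tag{19}$$

We again suppress errors $o(1)$. Every large job after $t_*$ has size at least
$$\tfrac12+\tfrac12(D-\delta_0)\ \ge\ P:=0.6817-1.914\eta .$$
For $t>\max\{r,t_*\}$, we claim that
$$c_t\ge p_t\Bigl(\omega(L_t)-\frac{\delta(L_t)}P\Bigr)+\begin{cases}\min\{\theta,q(x)\}&\text{if $t$ is the $(xm)$-th marked job},\\0&\text{if $t$ is unmarked}.\end{cases}\tag{20}$$
For a large job, this follows from $c_t\ge\theta+\omega-\delta$ and $P\le p_t\le1$. Any other job has $c_t=p_t$. Then (20) is clear if the job is unmarked, and it follows from Lemma 7 if the job is marked and $\omega=0$. If it is marked and $\omega>0$, then $L_t>v_0$, and $p_t(1-\omega)\ge(\frac12-2\eta)(1-k\eta)\ge\theta$.

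**Case 1: $r\ge t_*$.** Write $L_r=(1+z)L_*$, and let $x_0m$ marked jobs arrive by time $r$. By Lemma 7,
$$zL_*\ge b\int_0^{x_0}\min\{0.29+1.15x,\ 0.4165\}\,dx,$$
so $x_0\le0.0168+2.401\,zL_*/b$. Since $\theta\le\delta_0<q(0)$, summing (20) gives
$$\mathrm{loss}\le\theta x_0+\frac1P\int_{L_r}^\infty\delta\le\frac{2k\Lambda^2}P\Bigl[(0.0154+1.92z)\,g(z)+\int_z^\infty g\Bigr].$$
Here we used $\theta\le2kL_*g(z)$, $P/\Lambda\le0.9163$, and $P/b\le0.7964$. Appendix A.4 bounds the bracket by $0.00532$ and shows that
$$0.0198\,\Lambda^2/P\le0.018+0.978\eta^2.\tag{21}$$
Together, these prove (19).

**Case 2: $r<t_*$.** By (11), the jobs in $(r,t_*]$ contribute to $\frac1m\sum c_t$ at least
$$Z=\frac1\kappa\int_{\delta_0}^{\max\{\theta,\delta_0\}}\frac{\theta-u}{1-u}\,du .$$
Summing (20) over the later jobs gives $\mathrm{loss}\le H+E$, where
$$H=\int_0^{1/2}(\theta-q(x))^+dx-Z,\qquad E=\frac1P\int_{L_*}^\infty\delta .$$
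Appendix A.1 gives $\int_0^\infty g<0.00378$. With (21), we obtain $E\le0.0141\Lambda^2/P\le0.0129+0.978\eta^2$. Appendix A.5 shows that $H\le0.0052$ if $\theta\le0.45$, and that $H\le0.0086$ in general. This proves (19) for $\theta\le0.45$.

Now let $\theta>0.45$. Since $\theta\le D$, we have $\eta<0.0135$, and hence $b\ge0.829$, $\Lambda\le0.7519$, and $P\ge0.6558$. Moreover, $\theta-\delta_0>0.311>q(0.06)$. Up to the $(0.06m)$-th marked job, (20) therefore holds without the term $\delta/P$. These marked jobs raise the average load by at least $\int_0^{0.06}q>0.0214\,\Lambda$. So $E$ may be replaced by
$$\frac{2k\Lambda^2}P\int_{0.0214}^\infty g\ \le\ \frac{3.72\cdot0.7519^2}{0.6558}\cdot0.00282<0.0091,$$
using Appendix A.1 again. Then $\mathrm{loss}\le0.0177$.

This establishes (19) in all cases. Hence (14) and (12) hold, which proves Theorem 1. ∎

## 5 Conclusion

One random choice between two schedules beats every deterministic algorithm on infinitely many numbers of machines. Our proof does not give a practical threshold on $m$, and it leaves open whether randomization helps for every $m\ge6$. The optimal randomized ratio for large $m$ now lies between about $1.583$ and $1.887$. Our analysis bounds the optimum only through the average load, the largest job, and the number of jobs above half the optimum. Stronger bounds on the optimum, or several followers with different caps, may lower the ratio further.

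## A Step-by-Step Numerical Verification for Theorem 1

**A.1 The functions $\chi$ and $g$.** The two pieces of $\rho_0$ meet at $v_1\approx0.900854$, where $\rho_0(v_1)\approx0.711976$. Also $\rho_0(1)=0.895$. Hence
$$\int_{v_0}^1\frac1{\rho_0}=\frac{\ln(2\rho_0(v_1))}{2.9}+\frac{\ln(0.895/\rho_0(v_1))}{1.846}\approx0.245807,\qquad \xi=1-v_0-\frac12\int_{v_0}^1\frac1{\rho_0}\approx0.049338 .$$
Substituting $v=1/(1+z)$ and integrating by parts gives
$$\int_0^\infty g=\frac{1/v_0-1-\xi}2-\frac14\int_{v_0}^1\frac{dv}{v^2\rho_0(v)}\approx0.079372-0.075594<0.00378 .$$
The last integral is evaluated with the antiderivative $\frac a{c^2}\ln\frac{av-c}v+\frac1{cv}$ of $\frac1{v^2(av-c)}$.

The function $g$ is convex, has $g(0)=\xi$ and $g'(0)\approx-0.392003$, and vanishes for $z\ge0.2081$. On $[0,0.11]$, we have $g''=0.923\,v^3/\rho_0(v)^2\in[1.15,1.34]$. On this interval, therefore,
$$0.04933-0.3921z+0.57z^2\le g(z)\le0.04934-0.392z+0.67z^2.\tag{22}$$
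In particular, $\int_{0.0214}^\infty g<0.00282$.

**A.2 The bound on $L_*$.** Put $w=\frac12-2\eta$ and
$$n_1=\int_{v_0}^1\frac1Q=\frac1{1.718}\ln\Bigl(1+\frac{1.718(1-v_0)}w\Bigr)<0.41 .$$
The inequality $\frac12\le\int_{L_*}^11/Q$ gives
$$L_*\le v_0-\frac w{2.9}\bigl(1-e^{-2.9(1/2-n_1)}\bigr).$$
The right side is convex in $w$, because $w(1+c/w)^{2.9/1.718}$ is convex for $c>0$. It is below $0.744$ at $\eta=0$ and below $0.8047$ at $\eta=0.105$. Hence it is at most $\Lambda$.

**A.3 Inequality (17).** Set $\tilde p=q(x)$ with $0\le x\le\frac14$, and divide the right side by $b$. If the positive part vanishes, the quotient is at most
$$(0.29+1.15x)(2.451-2.9x)\le0.997 .$$
Otherwise, using $b\ge0.646$, it is at most
$$0.9214+1.868x-10.83x^2-14.86x^3<0.995,$$
where the maximum is attained near $x=0.075$.

**A.4 Case 1 of Step 4.** For $z\le0.11$, (22) bounds the bracket by
$$0.00454+0.03937z-0.5462z^2+1.097z^3<0.00532,$$
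where the maximum is attained near $z=0.041$. For $z\ge0.11$, convexity gives $g(z)\le0.147\,(0.2081-z)^+$, so the bracket is below $0.004$.

For (21), expand
$$(0.018+0.978\eta^2)P-0.0198\Lambda^2\ \ge\ 0.00131-0.0516\eta+0.66\eta^2-1.872\eta^3 .$$
On $[0,0.105]$, this cubic is smallest near $\eta=0.05$, where it exceeds $0.0001$.

**A.5 Case 2 of Step 4.** Put $\zeta=\frac12-\theta\ge3.72\eta$. Then $b\ge0.856-0.538\zeta$ and $\delta_0\le0.1366+0.029\zeta$. We have
$$\int_0^{1/2}(\theta-q)^+\le\frac{\bigl((\theta-0.29b)^+\bigr)^2}{2.3b}+\frac{(\theta-0.5775b)^+}4 .$$
Both terms vanish for $\zeta\ge0.3$. The second is always below $0.0015$ and vanishes for $\zeta\ge0.01$. For $\zeta\le0.3$, the first is at most
$$\frac{\bigl((0.2518-0.8439\zeta)^+\bigr)^2}{1.9688-1.2374\zeta}\le(0.1795-0.545\zeta)^2 .$$
In the same range, replacing $\delta_0$ by its upper bound and applying Jensen's inequality gives
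$$Z\ge\frac{(0.3634-1.029\zeta)^2}{5.251+2.222\zeta}\ge(0.1585-0.483\zeta)^2 .$$
In both displays, the last step compares the square root of the fraction with its tangent at $\zeta=0$. Where positive, the first square root is concave and the second is convex.

The difference of the two squares is $(0.021-0.062\zeta)(0.338-1.028\zeta)$. It decreases on $[0,0.3]$, and it is below $0.0071$ at $\zeta=0$ and below $0.0052$ at $\zeta=0.05$. Hence $H\le0.0086$ in general, and $H\le0.0052$ for $\theta\le0.45$.
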